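\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
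\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Inverse spectral problem for complex potentials]{Gelfand--Levitan and Killip--Simon theorems for non-self-adjoint Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider half-line Schr\"odinger operators $H$ with complex potentials $q$ and the Dirichlet boundary condition. Pushnitski and \v{S}tampach associated with $H$ a spectral pair $(\nu,\psi)$, made of a spectral measure of $\abs{H}$ and a phase function, and left open the question of which pairs occur. We answer this question for locally integrable and for square integrable potentials. In the second case, $q\mapsto(\nu,\psi)$ is a bijection onto the set of pairs such that $\nu$ has finite relative entropy and $\psi$ agrees, off a Lieb--Thirring sequence, with a meromorphic function of finite weighted spherical area in the right half-plane, equal to one at $+\infty$. We prove an exact sum rule that equates the sum of these three quantities with $\frac14\int((\Re q)^2+2(\Im q)^2)\dd x$.
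\end{abstract}

\maketitle

\section{Overview and Background}

\subsection{Overview}
The subject of this paper is the Schr\"odinger operator
\begin{equation}
Hf=-f''+qf,\qquad f(0)=0,\qquad q=V+\ii W,
\label{a1}
\end{equation}
on $\bbR_+=(0,\infty)$, where $V$ and $W$ are real-valued. We treat only the Dirichlet boundary condition.

In \cite{PS1}, Pushnitski and \v{S}tampach found a substitute for the spectral measure in the discrete version of this setting. To a bounded complex symmetric Jacobi matrix $J$ with positive off-diagonal entries they attached a spectral measure $\nu$ of $\abs{J}$ and a \emph{phase function} $\psi$. They proved that $J\mapsto(\nu,\psi)$ is injective, and that every probability measure of compact infinite support in $[0,\infty)$ occurs together with every phase function satisfying $\abs\psi\leq1$. In \cite{PS2,PS3} they defined $(\nu,\psi)$ for the operator \eqref{a1} with bounded or integrable $q$ and proved injectivity. The other half of the inverse problem, the description of the image, is left open there; see \cite[Sections 1 and 2]{PS2}.

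We describe the image for the two classes of potentials that have the best known descriptions in the self-adjoint theory. Theorem~\ref{thm.GL} deals with $q\in L^1_\loc[0,\infty)$ and extends the theorem of Gelfand and Levitan. Theorem~\ref{thm.KS} deals with $q\in L^2(\bbR_+)$ and extends the theorem of Killip and Simon. In both cases the measures $\nu$ that occur are exactly the spectral measures of real potentials that are supported in $[0,\infty)$. The phase function, which is arbitrary for Jacobi matrices, turns out to be rigid. For $q\in L^2$ it is, off a countable set, the restriction of a meromorphic function, and a weighted area of the image of this function on the Riemann sphere appears as a new term in the trace formula.

The results are stated in Section~\ref{sec.main}. Theorem~\ref{thm.GL} is proved in Sections~\ref{sec.b}--\ref{sec.e} and Theorem~\ref{thm.KS} in Sections~\ref{sec.f}--\ref{sec.h}. Section~\ref{sec.ex} contains an example.

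\subsection{Self-adjoint Schr\"odinger operators}
We recall the two classical results for comparison; the proofs below do not rely on them. Let $q=V$ be real and let $\rho$ be a spectral measure of $H$. For $q=0$ it equals
$$
\dd\nu_0(s)=\pi^{-1}\sqrt s\,\dd s,\qquad s\geq0.
$$
Gelfand and Levitan \cite{GL} described the possible $\rho$ through the regularity of the Fourier transform of $\rho-\nu_0$ in the variable $\sqrt s$. For $V\in L^1_\loc$ the regularity condition is the local integrability of
$$
-2\int\frac{\sin(2x\sqrt s)}{\sqrt s}\,\dd(\rho-\nu_0)(s),
$$
which is the $A$-function of \cite{GS}; see Remling \cite{Rem}.

Killip and Simon \cite{KS2} proved that $V\in L^2(\bbR_+)$ if and only if $\rho$ satisfies four conditions. The support of $\rho$ consists of $[0,\infty)$ and a sequence of negative points $E_j$; the sum $\sum\abs{E_j}^{3/2}$ is finite; a logarithmic integral of the density of $\rho$ is finite; and a logarithmic integral of a maximal function of $\rho-\nu_0$ is finite. This contains the theorem of Deift and Killip \cite{DK} that the absolutely continuous spectrum fills $[0,\infty)$.

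\section{Main results}\label{sec.main}

\subsection{Spectral pairs}
For $q\in L^1_\loc[0,\infty)$ put
$$
\eps=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\bJ=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\bq=VI+W\bJ,\quad
L=\eps\Bigl(-\frac{\dd^2}{\dd x^2}+\bq\Bigr).
$$
The matrix $\eps\bq$ is real symmetric, and $L\bJ=-\bJ L$. The change of coordinates $(f_1,f_2)\mapsto(f_1-\ii f_2,f_1+\ii f_2)/\sqrt2$ turns $L$ into the hermitisation $\left(\begin{smallmatrix}0&H\\H^*&0\end{smallmatrix}\right)$ used in \cite{PS1,PS2}. Let $\Phi(x,\lambda)$ be the $2\times2$ solution of $L\Phi=\lambda\Phi$ with $\Phi(0)=0$ and $\Phi'(0)=I$. For compactly supported $f\in L^2(\bbR_+;\bbC^2)$ set
$$
\wh f(\lambda)=\int_0^\infty\Phi(x,\lambda)^Tf(x)\,\dd x.
$$

By a \emph{pair} $(\nu,\psi)$ we mean a locally finite measure $\nu\geq0$ on $[0,\infty)$ and a function $\psi\in L^\infty(\nu)$ with $\abs\psi\leq1$ and $\psi(0)=1$. The \emph{matrix of the pair} is the measure on $\bbR$ given by
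\begin{equation}
\Sigma(\Delta)=\Sigma_+(\Delta)+\bJ\Sigma_+(-\Delta)\bJ^{-1},\qquad
\dd\Sigma_+=\frac12\begin{pmatrix}1+\Re\psi&-\Im\psi\\-\Im\psi&1-\Re\psi\end{pmatrix}\dd\nu.
\label{a2}
\end{equation}
In this way pairs correspond bijectively to the non-negative real symmetric matrix measures with $\Sigma(-\Delta)=\bJ\Sigma(\Delta)\bJ^{-1}$. Note that $\Sigma(\{0\})=\nu(\{0\})I$, and that $\nu$ is the image of $\Sigma_{11}$ under $\lambda\mapsto\abs\lambda$.

We say that $\Sigma$ is a \emph{spectral matrix of $q$ on $[0,a]$} if
\begin{equation}
\norm{\wh f}_\Sigma^2:=\int_\bbR\jap{\dd\Sigma(\lambda)\wh f(\lambda),\wh f(\lambda)}=\norm f^2
\label{a3}
\end{equation}
for all $f\in L^2$ supported in $[0,a]$. If this holds for every $a$, we call $(\nu,\psi)$ a \emph{spectral pair of $q$}.

\begin{proposition}[Direct problem]\label{prp.direct}
Every $q\in L^1_\loc[0,\infty)$ has a spectral pair. If $q\in L^2(\bbR_+)$, it has exactly one.
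\end{proposition}

For bounded or integrable $q$ this is the pair of \cite{PS2,PS3}. We normalise $\nu$ as in \cite{PS1}, so on $(0,\infty)$ it is twice the measure of \cite{PS2,PS3}.

\subsection{Locally integrable potentials}
For a real compactly supported $B\in L^1(\bbR_+)$ denote
$$
\calT B(k)=\int_0^\infty B(x)\,\ee^{-kx}\sin(kx)\,\dd x.
$$
As a function of $s=k^2$, this is bounded and analytic for $\Re s>0$.

\begin{theorem}[Inverse problem in $L^1_\loc$]\label{thm.GL}
$\,$
\begin{enumerate}[\rm (i)]
\item Uniqueness: two potentials in $L^1_\loc[0,\infty)$ with a common spectral pair coincide almost everywhere.
\item Description of the image: a pair $(\nu,\psi)$ is a spectral pair of some complex $q\in L^1_\loc[0,\infty)$ if and only if the following two conditions hold.
\begin{enumerate}
\item[\rm(GL1)] The integral $\int(1+s^2)^{-1}\dd\nu(s)$ is finite, and the distribution
$$
A(x)=-2\int_{[0,\infty)}\frac{\sin(2x\sqrt s)}{\sqrt s}\,\dd(\nu-\nu_0)(s)
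$$
belongs to $L^1_\loc(\bbR)$.
\item[\rm(GL2)] For every $b>0$ there is a real compactly supported $B\in L^1(\bbR_+)$ such that
$$
\int_{(0,\infty)}\Bigl|\psi(s)-\exp\Bigl(\frac{2\ii}{\sqrt s}\,\calT B(\sqrt s)\Bigr)\Bigr|\,\ee^{b\sqrt s}\,\dd\nu(s)<\infty.
$$
\end{enumerate}
\end{enumerate}
\end{theorem}

Part (i) and the necessity in (ii) are proved in Section~\ref{sec.c}, and the sufficiency in Section~\ref{sec.e}.

\subsection{Square integrable potentials}
Write $\dd\nu=w\,\dd\nu_0+\dd\nu_{\rm s}$ with $\nu_{\rm s}$ singular, and define the relative entropy
$$
\calS(\nu)=\int_0^\infty(w-1-\log w)\,\dd\nu_0+\nu_{\rm s}([0,\infty))\in[0,\infty].
$$
For a function $\Psi$ meromorphic in $\Re s>0$, let $\Psi^\#=\abs{\Psi'}/(1+\abs\Psi^2)$ be its spherical derivative, and define the weighted spherical area
$$
\calA(\Psi)=\iint_{\Re s>0}\omega(s)\,\Psi^\#(s)^2\,\dd^2s,\qquad
\omega(s)=\Re s^{3/2}+\abs{\Im s^{3/2}}.
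$$
Here $\dd^2s$ is the planar Lebesgue measure. The weight satisfies
\begin{equation}
\abs s^{1/2}\Re s\leq\omega(s)\leq3\abs s^{1/2}\Re s.
\label{a4}
\end{equation}
We call a pair \emph{admissible} if the following three conditions hold.
\begin{enumerate}
\item[(KS1)] $\calS(\nu)<\infty$.
\item[(KS2)] There is a meromorphic function $\Psi$ in $\Re s>0$ with $\abs\Psi=1$ on $\bbR_+$, $\Psi(s)\to1$ as $s\to+\infty$ and $\calA(\Psi)<\infty$, such that $\psi=\Psi$ holds $\nu$-a.e. on $\bbR_+$ outside the set of atoms of $\nu$.
\item[(KS3)] The atoms $s_j>0$ at which $\psi(s_j)\neq\Psi(s_j)$ satisfy $\sum_js_j^{3/2}<\infty$.
\end{enumerate}
By (KS1) we have $w>0$ a.e., so the pair determines $\Psi$. We call the $s_j$ the \emph{exceptional points}. Put
$$
\calZ(\nu,\psi)=\calS(\nu)+\frac4{3\pi}\calA(\Psi)+\frac43\sum_js_j^{3/2},\qquad
\calE(q)=\frac14\int_0^\infty(V^2+2W^2)\,\dd x.
$$

\begin{theorem}[Inverse problem in $L^2$]\label{thm.KS}
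The map $q\mapsto(\nu,\psi)$ is a bijection from $L^2(\bbR_+;\bbC)$ onto the set of admissible pairs, and $\calE(q)=\calZ(\nu,\psi)$, that is,
\begin{equation}
\frac14\int_0^\infty\bigl((\Re q)^2+2(\Im q)^2\bigr)\dd x=\calS(\nu)+\frac4{3\pi}\calA(\Psi)+\frac43\sum_js_j^{3/2}.
\label{a5}
\end{equation}
\end{theorem}

Thus $\nu$, $\Psi$ and the values of $\psi$ on any sequence of atoms with $\sum s_j^{3/2}<\infty$ can be prescribed independently of each other. Below, vague convergence of measures means convergence against continuous functions of compact support.

\begin{theorem}[Homeomorphism]\label{thm.homeo}
Let $q_n,q\in L^2(\bbR_+)$. Then $q_n\to q$ in $L^2$ if and only if the spectral matrices converge vaguely and $\calZ(\nu_n,\psi_n)\to\calZ(\nu,\psi)$.
\end{theorem}

\subsection{Consequences}

\begin{theorem}\label{thm.cons}
$\,$
\begin{enumerate}[\rm (i)]
\item Let $q\in L^2(\bbR_+;\bbC)$. The absolutely continuous spectrum of $\abs H$ has essential support $[0,\infty)$. The spectrum of $\abs H$ is simple except possibly for double eigenvalues at exceptional points, and
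$$
\sum_js_j^{3/2}\leq\frac3{16}\int_0^\infty(V^2+2W^2)\,\dd x.
$$
\item A potential $q\in L^2$ is real if and only if $\Psi=1$ and all $\psi(s_j)$ are real. In this case the numbers $-s_j$ are the negative eigenvalues of $H$.
\item If $(\nu,\psi)$ is a spectral pair of a complex potential in $L^1_\loc$ (resp. $L^2$), then $\nu$ is a spectral measure of a real potential in $L^1_\loc$ (resp. $L^2$).
\end{enumerate}
\end{theorem}

Theorems~\ref{thm.homeo} and \ref{thm.cons} are proved in Section~\ref{sec.h}. For real $q$, the rule \eqref{a5} involves only the half-line spectral measure, whereas the sum rule in \cite{KS2} refers to an auxiliary operator on the whole line.

\subsection{The method}
For $\lambda=k^2>0$, the free equation $LU=\lambda U$ has solutions $\ee^{\pm kx}$ as well as $\ee^{\pm\ii kx}$. For this reason the integral defining the usual Gelfand--Levitan kernel diverges exponentially in general. We first use a fixed point theorem to find an auxiliary potential whose pair matches the given one at high energy with exponential accuracy. Relative to this potential the kernel is well defined.

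For the sum rule there is no single Jost function analytic in a half-plane. We use two objects, the determinant of the Jost matrix and the boundary value of the fastest decaying solution, and apply Green's formula to both at once on a sector of angle $\pi/4$. The second object is a vector, so the logarithm of its norm is only subharmonic. Its Laplacian gives the area term.

\subsection{Related literature}
The closest work is \cite{PS2,PS3}. For $q\in L^1(\bbR_+)$, the paper \cite{PS3} expresses $(\nu,\psi)$ through Jost solutions and computes the Born approximation, in which the transform $\calT$ appears. The leading terms in Lemma~\ref{lma.high}(iv) and the first identity in \eqref{f9} are versions of these formulas. Unbounded Jacobi matrices are treated in \cite{ELY}.

Marchenko \cite{Mar} developed an inverse theory for complex potentials in terms of a different object, a spectral distribution, whose characterisation includes a non-degeneracy hypothesis. The mixture of oscillating and exponential solutions is typical of operators of order higher than two, see \cite{BDT,Yur,Bon}. The use of exterior powers in Section~\ref{sec.f} is standard in that theory.

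Our uniqueness proof follows Bennewitz \cite{Ben}, and Section~\ref{sec.d} adapts the equation of \cite{GL}. Trace formulas of the type \eqref{a5} go back to \cite{ZF}. The strategy of combining semicontinuity with an inequality on a finite interval is due to Killip and Simon \cite{KS1,KS2}, and the matrix $\alpha$ in Section~\ref{sec.g} plays the role of their relative Wronskian. For Jacobi matrices, sum rules in the form ``relative entropy plus outliers'' are discussed in \cite{GNR}.

\section{Direct problem: proof of Proposition~\ref{prp.direct}}\label{sec.b}

\subsection{Notation and two identities}
We write $\lambda=k^2$, $k=\xi+\ii\eta$, and
$$
S=\{\abs\eta\leq\xi\},\qquad \calQ=\{\xi\geq0,\ \eta\geq0\},\qquad\Omega=S\cap\calQ .
$$
The ray $\xi=\eta>0$ will be called the \emph{diagonal}. Put $\gamma=\min(\xi,\eta)$ and $\Lambda=\diag(\ii k,-k)$. The equation $LU=k^2U$ reads $U''=(\Lambda^2+\bq)U$. For two solutions with the same $\lambda$, the Wronskian $U_1^T\eps U_2'-U_1'^T\eps U_2$ is constant. A subscript $0$ on $\Phi$, $X$, $\Sigma$ refers to $q=0$.

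Integration by parts gives $\wh{Lf}=\lambda\wh f-\eps f(0)$ for compactly supported $f$ with $Lf\in L^2$. For $a>1$, let $\chi$ be a translate of a fixed smooth cutoff, equal to $1$ on $[0,a-1]$ and to $0$ on $[a,\infty)$. If $LU=zU$, then
\begin{equation}
\eps U(0)=(\lambda-z)\wh{\chi U}(\lambda)-\wh g(\lambda),\qquad g=-\eps(2\chi'U'+\chi''U).
\label{b1}
\end{equation}
Hence, if $\Sigma$ is a spectral matrix on $[0,a]$ and $z\notin\bbR$,
\begin{equation}
\Bigl|\,\Bigl\|\frac{\eps U(0)}{\lambda-z}\Bigr\|_\Sigma-\norm{\chi U}\Bigr|\leq\frac{\norm g}{\abs{\Im z}}.
\label{b2}
\end{equation}
In particular, $\int(1+\lambda^2)^{-1}\dd\Sigma$ is bounded in terms of the restriction of $q$ to $[0,a]$.

For $\tau\in\bbR\cup\{\infty\}$, let $\Pi_\tau$ be the orthogonal projection onto the direction $(1,\tau)^T$, and let
\begin{equation}
\ee^{\ii\theta}=\frac{1-\ii\tau}{1+\ii\tau}.
\label{b3}
\end{equation}
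If $v$ is a unit vector in the kernel of $\Pi_\tau$, then \eqref{a2} gives
\begin{equation}
\Bigl\|\frac{\dd\Sigma_+}{\dd\nu}-\Pi_\tau\Bigr\|=\frac{\abs{\psi-\ee^{\ii\theta}}}2,\qquad
\Bigl\langle\frac{\dd\Sigma_+}{\dd\nu}v,v\Bigr\rangle=\frac{1-\Re(\psi\ee^{-\ii\theta})}2\geq\frac{\abs{\psi-\ee^{\ii\theta}}^2}4.
\label{b4}
\end{equation}

\subsection{The Weyl matrix}
We use the following facts of Titchmarsh--Weyl theory, see \cite{Wei} and \cite{PS2,PS3}. Let $q$ be in $L^2(\bbR_+)$, or in $L^1(\bbR_+)$ with compact support. Then $L$ with the Dirichlet condition is self-adjoint. For $z\notin\bbR$ there is a unique square integrable matrix solution $X(\cdot,z)$ of $LX=zX$ with $X(0,z)=\eps$. The function $M(z)=X'(0,z)$ is a Herglotz function with $M^T=M$. Its representing measure $\Sigma_q$ satisfies \eqref{a3}, and $L$ is unitarily equivalent to multiplication by $\lambda$ in $L^2(\Sigma_q)$.

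Since $L$ is real and anticommutes with $\bJ$,
\begin{equation}
\overline{X(x,z)}=X(x,\bar z),\qquad X(x,-z)=-\bJ X(x,z)\bJ^{-1},
\label{b5}
\end{equation}
so $\Sigma_q$ is the matrix of a pair. For $q=0$ and $k\in\calQ$ we have $X_0=\ee^{\Lambda x}\eps$ and $M=\Lambda\eps$, and the pair is $(\nu_0,1)$.

\begin{lemma}\label{lma.cont}
If $q_n\to q$ weakly in $L^2(\bbR_+)$, then $\Sigma_{q_n}\to\Sigma_q$ vaguely.
\end{lemma}
\begin{proof}
We have $\norm{\bq_nf}\leq\frac12\norm{f''}+C\norm f$ uniformly in $n$. Therefore the resolvents $(L_n-z)^{-1}$ are uniformly bounded from $L^2$ to the Sobolev space $H^2$, and
$X_n=\chi\eps-(L_n-z)^{-1}(L_n-z)\chi\eps$ is bounded in $H^2$. A weakly convergent subsequence converges locally in $C^1$, and its limit solves $LX=zX$ with $X(0)=\eps$. Thus $M_n\to M$ pointwise, which implies the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp.direct}]
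Let $q_a=q1_{[0,a]}$. By \eqref{b2}, the measures $\Sigma_{q_a}$, $a\geq2$, have a vague limit point $\Sigma$ as $a\to\infty$. Let $f$ be supported in $[0,x]$, with $f(0)=0$ and $Lf\in L^2$. The norm of $\lambda\wh f$ in $L^2(\Sigma_{q_a})$ equals $\norm{Lf}$ for $a>x$, so \eqref{a3} passes to the limit. Such $f$ are dense in $L^2(0,x)$, and existence follows.

If $q\in L^2$, then $X\in H^2$. Taking $U=Xc$ in \eqref{b2} and letting $a\to\infty$, we see that $\int\abs{\lambda-z}^{-2}\dd\Sigma$ is determined by $q$ for all $z\notin\bbR$. This determines $\Sigma$.
\end{proof}

\subsection{High energy estimates}
Let $q\in L^1$ be supported in $[0,a]$. Denote by $E(x,k)$ the solution of $LE=k^2E$ that equals $(0,\ee^{-kx})^T$ for $x\geq a$. It is entire in $k$ and real for real $k$. Put
$$
\tau(k)=\frac{E_1(0,k)}{E_2(0,k)},\qquad u(x,k)=\Phi(x,k^2)\begin{pmatrix}1\\\tau(k)\end{pmatrix}.
$$

\begin{lemma}\label{lma.high}
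There are $k_0$ and $C$, depending only on $a$ and on a bound for $\norm q_{L^1}$, such that the following holds for $\abs k\geq k_0$ and $0\leq x\leq a$.
\begin{enumerate}[\rm (i)]
\item The solution $X(x,k^2)$ extends continuously to $k\in\calQ$, and
$$
\abs k\,\norm{X-\ee^{\Lambda x}\eps}+\norm{X'-\Lambda\ee^{\Lambda x}\eps}\leq C\ee^{-\gamma x}.
$$
Moreover, $M(k^2)-\Lambda\eps\to0$ as $k\to\infty$ along the diagonal.
\item For $k\in S$ we have $\abs{E(0,k)-(0,1)^T}\leq C/\abs k$ and
$$
\abs k\,\norm{\Phi-\Lambda^{-1}\sinh\Lambda x}+\norm{\Phi'-\cosh\Lambda x}\leq C\abs k^{-1}\ee^{\xi x},\qquad
\abs E+\abs k^{-1}\abs{E'}\leq C\ee^{-\xi x}.
$$
\item For $k\in S$ we have $\abs k\abs u+\abs{u'}\leq C\ee^{\abs\eta x}$.
\item Let $\theta=-2\arctan\tau$. For $s=k^2>k_0^2$ the pair of $q$ has the form $\dd\nu=w\,\dd\nu_0$, $\psi=\ee^{\ii\theta(k)}$, and
$$
k(1-w)=\int_0^aV(x)\sin(2kx)\,\dd x+R_1(k),\qquad \tfrac12k\theta(k)=\calT W(k)+R_2(k),
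$$
where $\abs{R_1}\leq C/k$ for real $k$ and $\abs{R_2}\leq C/\abs k$ for $k\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G(x,y)=(2\Lambda)^{-1}(\ee^{\Lambda\abs{x-y}}-\ee^{\Lambda(x+y)})$. Consider the equations
\begin{align*}
X(x)&=\ee^{\Lambda x}\eps+\int_0^aG(x,y)\bq X\,\dd y,\\
\Phi(x)&=\Lambda^{-1}\sinh\Lambda x+\int_0^x\Lambda^{-1}\sinh(\Lambda(x-y))\bq\Phi\,\dd y,\\
E(x)&=(0,\ee^{-kx})^T+\int_x^a\Lambda^{-1}\sinh(\Lambda(y-x))\bq E\,\dd y,
\end{align*}
in the supremum norms with the weights $\ee^{\gamma x}$, $\ee^{-\xi x}$ and $\ee^{\xi x}$ respectively. In the stated ranges of $k$, each integral operator has norm $O(1/\abs k)$. Iteration gives the bounds in (i) and (ii), and also
\begin{equation}
M=\Lambda\eps-\int_0^a\ee^{\Lambda x}\bq\,\ee^{\Lambda x}\eps\,\dd x+O(\abs k^{-1}),\qquad kE_1(0,k)=-\calT W(k)+O(\abs k^{-1}).
\label{b6}
\end{equation}
The first formula completes (i), and the second one gives the bound on $R_2$.

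For (iii), consider the system
$$
u_1(x)=\frac{\sin kx}k+\int_0^x\frac{\sin k(x-y)}k(\bq u)_1\dd y,\qquad
u_2(x)=\int_0^aG_{22}(x,y)(\bq u)_2\,\dd y.
$$
Since $\xi\geq\abs\eta$, its operator has norm $O(1/\abs k)$ for the weight $\ee^{-\abs\eta x}$. Its solution obeys the bound in (iii), solves $Lu=k^2u$, and has $u(0)=0$, $u_1'(0)=1$. For $x\geq a$ the component $u_2$ is a multiple of $\ee^{-kx}$, so the Wronskian of $u$ and $E$ vanishes. At $x=0$ this says that $u_2'(0)=\tau$.

Finally, let $k$ be real. The columns of $X$ span the solutions with $U'=\Lambda U$ for $x\geq a$. Hence $E=X\eps E(0)$ and
\begin{equation}
M\eps E(0,k)=E'(0,k).
\label{b7}
\end{equation}
As $E$ is real, $\Im M$ annihilates $(\tau,-1)^T$. So $\Im M=kw\Pi_\tau$ with $kw=\Tr\Im M$, and (iv) follows from \eqref{b4} and \eqref{b6}.
\end{proof}

\section{Uniqueness and necessity in Theorem~\ref{thm.GL}}\label{sec.c}

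\subsection{Comparison with the truncated potential}

\begin{lemma}\label{lma.comp}
Let $a>1$, and let the matrix $\Sigma$ of a pair $(\nu,\psi)$ be a spectral matrix of $q$ on $[0,a]$. Let $\theta$ and $k_0$ refer to $q_a=q1_{[0,a]}$. Then
\begin{gather}
\Bigl\|\int_\bbR\frac{\dd(\Sigma-\Sigma_{q_a})(\lambda)}{\abs{\lambda-k^2}^2}\Bigr\|\leq C\ee^{-(a-1)\gamma},\qquad \gamma\geq1,\ \abs k\geq k_0,
\label{c1}\\
\int_{k_0^2}^\infty\abs{\psi(s)-\ee^{\ii\theta(\sqrt s)}}^2\,\ee^{(a-1)\sqrt s}\,\dd\nu(s)<\infty.
\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
Let $X$ and $E$ refer to $q_a$. Apply \eqref{b2} with $U=Xc$, $\abs c=1$, to both $\Sigma$ and $\Sigma_{q_a}$. We have $\norm{\chi U}\leq C$, $\norm g\leq C\abs k\ee^{-(a-1)\gamma}$ and $\Im k^2\geq\abs k$. This gives \eqref{c1}.

Next take $U=E(\cdot,k)$ in \eqref{b1} and write $g_k$ for $g$. At $\lambda=k^2$ we get $\eps E(0,k)=-\wh{g_k}(k^2)$. The map $k\mapsto g_k\in L^2(0,a)$ is entire, and $\norm{g_k}\leq C\abs k\ee^{-(a-1)\xi}$ for large $k\in S$. By Cauchy's estimate, for large integers $n$,
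$$
g_k=\sum_{j\geq0}(k-n)^jg_{n,j},\qquad\norm{g_{n,j}}\leq Cn\,\ee^{-(a-1)n}2^{-j}.
$$
We apply \eqref{a3} to each $g_{n,j}$ and sum. It follows that the function $\eps E(0,\sqrt\lambda)$, restricted to $n\leq\sqrt\lambda\leq n+1$, has norm at most $Cn\,\ee^{-(a-1)n}$ in $L^2(\Sigma)$. The vector $\eps E(0,k)$ lies in the kernel of $\Pi_\tau$ and its length tends to $1$. So \eqref{c2} follows from \eqref{b4}.
\end{proof}

\subsection{Uniqueness}
Theorem~\ref{thm.GL}(i) follows from the next local statement.

\begin{proposition}\label{prp.uniq}
If $\Sigma$ is a spectral matrix of both $q_1$ and $q_2$ on $[0,a]$, $a>1$, then $q_1=q_2$ a.e. on $[0,(a-1)/2]$.
\end{proposition}
\begin{proof}
Truncate both potentials at $a$. By \eqref{c1}, $\Im(M_1-M_2)=O(\abs k^2\ee^{-(a-1)\gamma})$; the imaginary part is entrywise because $M_j^T=M_j$. By the gradient estimate for harmonic functions, the $k$-derivative of $M_1-M_2$ obeys the same bound on the diagonal. Integrating from infinity and using Lemma~\ref{lma.high}(i), we get $M_1-M_2=O(\abs k^2\ee^{-(a-1)\xi})$ there.

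Fix $x<(a-1)/2$. The solutions $\Theta_j=X_j-\Phi_jM_j$ have the Cauchy data $(\eps,0)$. Therefore
\begin{align*}
P_1&=\Theta_1\Phi_2'^T-\Phi_1\Theta_2'^T=X_1\Phi_2'^T-\Phi_1X_2'^T-\Phi_1(M_1-M_2)\Phi_2'^T,\\
P_2&=\Phi_1\Theta_2^T-\Theta_1\Phi_2^T=\Phi_1X_2^T-X_1\Phi_2^T+\Phi_1(M_1-M_2)\Phi_2^T
\end{align*}
are real entire functions of $\lambda$ of order at most $1/2$. By Lemma~\ref{lma.high}, $P_1\to\eps$ and $P_2\to0$ as $\lambda\to\pm\ii\infty$. The Phragm\'en--Lindel\"of principle gives $P_1=\eps$ and $P_2=0$. The Wronskian identities for $\Phi_2$ and $\Theta_2$ give $\Phi_1=P_1\eps\Phi_2+P_2\eps\Phi_2'$. Hence $\Phi_1=\Phi_2$ on $[0,(a-1)/2)$, and so $q_1=q_2$ there.
\end{proof}

\subsection{Flat measures}
In this subsection $\mu$ is a real signed measure on $\bbR$ with $\int(1+\lambda^2)^{-1}\dd\abs\mu<\infty$. We associate with it the distribution
$$
A_\mu(t)=\int_{[0,\infty)}\frac{\sin(t\sqrt s)}{\sqrt s}\,\dd\mu(s).
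$$
We call $\mu$ \emph{$b$-flat} if for some $N$
$$
\int_\bbR\frac{\dd\mu(\lambda)}{\abs{\lambda-k^2}^2}=O(\abs k^N\ee^{-b\eta}),\qquad k\to\infty,\quad1\leq\eta\leq\xi.
$$

\begin{lemma}\label{lma.flat}
$\,$
\begin{enumerate}[\rm (i)]
\item Let $\mu$ be $b$-flat and $0<b'<b$. There are arbitrarily large $k_1$ with the following property. The boundary of the sector $S_1=\{2\abs\eta\leq\xi-k_1\}$ carries a complex measure $\mu^\sharp$ such that $\int\abs k^n\ee^{b'\abs\eta}\dd\abs{\mu^\sharp}<\infty$ for all $n$, and
\begin{equation}
\int_{(k_1^2,\infty)}g(\sqrt s)\,\dd\mu(s)=\int g\,\dd\mu^\sharp
\label{c3}
\end{equation}
whenever $g$ is analytic near $S_1$ and $\abs{g(k)}\leq C\abs k^{-4}\ee^{b'\abs\eta}$ on $S_1$.
\item If $\mu$ is $b$-flat, then $A_\mu$ is smooth on $(-b,b)$.
\item If $\mu$ is supported in $[0,\infty)$ and $A_\mu$ is smooth on $(-3b,3b)$, then $\mu=\mu_1+\mu_2$, where all moments of $\abs{\mu_1}$ are finite and $\mu_2$ is $b$-flat.
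\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $m(k)=\int\bigl(\frac1{\lambda-k^2}-\frac\lambda{1+\lambda^2}\bigr)\dd\mu(\lambda)$. Then $\Im m=O(\abs k^{N+2}\ee^{-b\eta})$, and so $m'$ obeys the same bound for $2\leq\eta\leq\xi/2$. Integrating $m'$, we find that $m$ has a common limit $c$ along all rays of slope $1/2$ in this region, that $c$ is real, and that $m-c=O(\abs k^{N+2}\ee^{-b\eta})$ there. By reflection the same holds below the real axis.

For almost every $k_1$, the function $\log\abs{\lambda-k_1^2}$ is locally integrable with respect to $\abs\mu$. Take a large such $k_1$ and set $\dd\mu^\sharp=(\pi\ii)^{-1}(m(k)-c)k\,\dd k$, with $\partial S_1$ oriented clockwise. Replace $g$ by $g\ee^{-\delta k}$. The theorems of Fubini and Cauchy give \eqref{c3} with the contour $\partial(S_1\cap\{\abs\eta\leq2\})$ in place of $\partial S_1$. The bound on $m-c$ allows us to deform this contour to $\partial S_1$. It remains to let $\delta\to0$.

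(ii) Apply \eqref{c3} to $g(k)=k^{-1}\int\varphi(t)\sin(tk)\dd t$ with $\varphi\in C_c^\infty(-b',b')$. It shows that on $(-b',b')$, the distribution $A_\mu$ differs by an entire function from the smooth function $\int k^{-1}\sin(tk)\dd\mu^\sharp$.

(iii) Let $\sigma$ be the even measure on $\bbR$ whose image under $t\mapsto t^2$ is $\mu$. Its Fourier transform is $A_\mu'$. Using an even cutoff, write $\sigma=\sigma_1+\sigma_2$, where $\sigma_1$ has an even Schwartz density and the Fourier transform of $\sigma_2$ vanishes on $(-\frac52b,\frac52b)$. Let $\mu_1$, $\mu_2$ be the images of $\sigma_1$, $\sigma_2$. The function
$$
g(t)=\frac{1-\cos(bt)/\cos(bk)}{t^2-k^2}\cdot\frac{1-\cos(bt)/\cos(b\bar k)}{t^2-\bar k^2}
$$
is entire of exponential type $2b$ and is $O(t^{-4})$ on $\bbR$. Mollifying its Fourier transform, we see that $\int g\,\dd\sigma_2=0$. For real $t$ and $\eta\geq1$ we have $g(t)=\abs{t^2-k^2}^{-2}(1+O(\ee^{-b\eta}))$. Since $\int\abs{\lambda-k^2}^{-2}\dd\abs{\mu_2}$ is polynomially bounded for $1\leq\eta\leq\xi$, the measure $\mu_2$ is $b$-flat.
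\end{proof}

\subsection{The range of $\calT$}

\begin{lemma}\label{lma.T}
Let $a,k_0>0$, and let $\ell_0$ be the ray $\{k_0+(1+\ii)t:t\geq0\}$. There is a bounded real-linear map $\calB:L^2(\ell_0)\to L^2((0,a);\bbR)$ with the following property. If $R$ is continuous on $k_0+S$, analytic inside, real on the real axis and $O(1/\abs k)$, then
$$
R(k)=\calT(\calB R)(k)+O(\ee^{-ak}),\qquad k\to+\infty.
$$
\end{lemma}
\begin{proof}
For real $k>k_0$, Cauchy's formula gives $R(k)=\pi^{-1}\Im\int_{\ell_0}R(\zeta)(k-\zeta)^{-1}\dd\zeta$. Substituting $(k-\zeta)^{-1}=(1+\ii)\int_0^\infty\ee^{-(1+\ii)(k-\zeta)x}\dd x$, we obtain
$$
R(k)=\Im\int_0^\infty r(x)\ee^{-(1+\ii)kx}\dd x,\quad
r(x)=\frac{2\ii}\pi\ee^{(1+\ii)k_0x}\int_0^\infty R(k_0+(1+\ii)t)\ee^{2\ii tx}\dd t.
$$
By Plancherel's theorem, $\norm{\ee^{-k_0x}r}\leq C\norm R_{L^2(\ell_0)}$. Hence $R(k)=G(k)+O(\ee^{-ak})$, where
$$
G(k)=\frac1{2\ii}\int_0^a\bigl(r(x)\ee^{-(1+\ii)kx}-\overline{r(x)}\ee^{-(1-\ii)kx}\bigr)\dd x.
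$$
The function $G$ is entire, bounded on $S$ and real on $\bbR$. The Fourier and Laplace transforms are bounded on $L^2$, so $\varphi(t)=2\Re G((1+\ii)t/2)$ has norm at most $C\norm R_{L^2(\ell_0)}$ in $L^2(\bbR_+)$. Define $B\in L^2(\bbR_+)$ by $\int_0^\infty B(x)\sin(tx)\dd x=\varphi(t)$. Poisson's formula in the half-plane $\Re k^2>0$ gives
$$
G(k)=\frac2\pi\int_0^\infty\frac{2k^2t}{4k^4+t^4}\varphi(t)\,\dd t=\int_0^\infty B(x)\ee^{-kx}\sin(kx)\,\dd x,\qquad k>0,
$$
because $2k^2t/(4k^4+t^4)$ is the sine transform of $\ee^{-kx}\sin kx$. We let $\calB R$ be the restriction of $B$ to $(0,a)$.
\end{proof}

For $q$ as in Lemma~\ref{lma.high}, define $\calK(q)\in L^2(0,a)$ and real $A_q,B_q\in L^1(0,a)$ by
\begin{equation}
\calK(q)(x)=\frac4\pi\int_{k_0}^\infty R_1(k)\sin(2kx)\,\dd k+\ii\,\calB R_2(x),\qquad A_q+\ii B_q=q+\calK(q).
\label{c4}
\end{equation}
Extend $A_q$ to $(-a,a)$ as an odd function, and let $\nu_q$ be the measure in the pair of $q$. Since $\dd\nu_0=\frac2\pi k^2\dd k$, Lemmas~\ref{lma.high}(iv) and \ref{lma.T} give
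\begin{equation}
-2A_{\nu_q-\nu_0}(2x)-A_q(x)\in C^\infty(-a,a),\qquad\theta(k)=\frac2k\calT B_q(k)+O(\ee^{-ak}).
\label{c5}
\end{equation}

\subsection{Necessity of (GL1) and (GL2)}
Let $(\nu,\psi)$ be a spectral pair of $q\in L^1_\loc$. The integral in (GL1) is finite by \eqref{b2}. By \eqref{c1}, the measure $\Tr(\Sigma-\Sigma_{q_a})$ is $(a-1)$-flat. On $[0,\infty)$ it equals $\nu-\nu_{q_a}$ up to a point mass at zero. By Lemma~\ref{lma.flat}(ii) and \eqref{c5}, $A-A_{q_a}$ is smooth for $\abs x<(a-1)/2$. Since $a$ is arbitrary, (GL1) holds.

Given $b$, take $a>2b+1$ and $B=B_{q_a}$. Then (GL2) follows from \eqref{c2}, \eqref{c5} and the Cauchy--Schwarz inequality. \qed

\section{The Gelfand--Levitan equation}\label{sec.d}

Let $\wt q\in L^1(0,\ell)$, with the corresponding $\wt L$ and $\wt\Phi$. We call a $2\times2$ kernel $F$ on $[0,\ell]^2$ \emph{regular} if it is real, commutes with $\bJ$, satisfies $F(x,y)^T=F(y,x)$, and has the form
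\begin{equation}
F(x,y)=\int U_1(x,t)U_2(y,t)^T\dd\sigma(t).
\label{d1}
\end{equation}
Here $\sigma$ is a complex measure on a parameter space, the $U_j(\cdot,t)$ are vector solutions of $\wt LU=\lambda(t)U$ with $U(0)=0$ and $\lambda(t)\in\bbC$, and
\begin{equation}
\int(1+\abs{\lambda(t)})^n\,\norm{U_1(\cdot,t)}_{C^1}\norm{U_2(\cdot,t)}_{C^1}\,\dd\abs\sigma(t)<\infty\quad\text{for all }n.
\label{d2}
\end{equation}
We denote a kernel and its integral operator by the same letter.

\begin{proposition}\label{prp.GL}
Let $F$ be regular and let $\Sigma$ be the matrix of a pair. Suppose that, with $\wh f$ computed for $\wt q$,
\begin{equation}
\norm{\wh f}_\Sigma^2=\jap{(I+F)f,f},\qquad f\in L^2((0,\ell);\bbC^2).
\label{d3}
\end{equation}
Then the equation
\begin{equation}
K(x,y)+F(x,y)+\int_0^xK(x,t)F(t,y)\,\dd t=0,\qquad0\leq y\leq x<\ell,
\label{d4}
\end{equation}
has a unique solution. It is real, of class $C^1$, and commutes with $\bJ$. Put $\kappa(x)=K(x,x)$ and define $q$ on $[0,\ell)$ by
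\begin{equation}
\bq=\wt\bq+\kappa'+K_x(x,x)+\eps K_y(x,x)\eps.
\label{d5}
\end{equation}
Then $\Sigma$ is a spectral matrix of $q$ on $[0,x]$ for every $x<\ell$. Moreover, $\Phi=(I+K)\wt\Phi$, and for every $f$ with absolutely continuous derivative
\begin{equation}
L(I+K)f=(I+K)\wt Lf+K_y(x,0)\eps f(0).
\label{d6}
\end{equation}
If $\wt q=0$, then $q$ is smooth.
\end{proposition}
\begin{proof}
\emph{Step 1: solvability.} Fix $x<\ell$, and let $\mathcal N$ be the kernel of $I+F$ in $L^2(0,x)$; it is finite-dimensional. Extend its elements by zero. By \eqref{d3}, $\mathcal N$ consists of those $f$ supported in $[0,x]$ for which $\norm{\wh f}_\Sigma=0$. Since $I+F\geq0$ on $L^2(0,\ell)$, each $f\in\mathcal N$ satisfies $f=-Ff$ on all of $(0,\ell)$. By \eqref{d1}, $f(0)=0$, $f'$ is absolutely continuous and $\wt Lf$ is continuous. The function $\wt Lf$ is supported in $[0,x]$ and has the transform $\lambda\wh f$, so it lies in $\mathcal N$. If $\mathcal N\neq\{0\}$, then $\wt L$ has an eigenvector in $\mathcal N$. This is a solution vanishing on $(x,\ell)$, which is impossible.

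So \eqref{d4} has a unique solution, and by uniqueness it is real and commutes with $\bJ$. With the inverse taken in $L^2(0,x)$,
$$
\kappa(x)=-F(x,x)+\int_0^x\bigl((I+F)^{-1}F(\cdot,x)\bigr)(t)^TF(t,x)\,\dd t,
$$
so $\kappa$ is symmetric. A symmetric matrix commuting with $\bJ$ is scalar. In particular, $\kappa\eps=\eps\kappa$; this is what prevents a first order term from appearing in Step~2.

\emph{Step 2: the differential equation.} Normalise $U_1$ and $U_2$ in $C^1$, and let $\mathfrak h=L^2(\abs\sigma)$. Define $U(x):\mathfrak h\to\bbC^2$ and $P(x):\bbC^2\to\mathfrak h$ by
$U(x)h=\int U_1(x,t)h(t)\dd\sigma$ and $P(x)c=U_2(x,\cdot)^Tc$. Then $F(x,y)=U(x)P(y)$. Let $\boldsymbol\lambda$ be the multiplication by $\lambda(t)$ in $\mathfrak h$. By \eqref{d2}, $U\boldsymbol\lambda^n$ and $\boldsymbol\lambda^nP$ are bounded, $U'$ and $P'$ are absolutely continuous in norm, and
$$
-\eps U''+\eps\wt\bq U=U\boldsymbol\lambda,\qquad-P''\eps+P\eps\wt\bq=\boldsymbol\lambda P.
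$$
The operator $G(x)=I+\int_0^xPU$ is invertible by Step~1. With $\Xi=UG^{-1}$ we have $K(x,y)=-\Xi(x)P(y)$. This gives the stated regularity of $K$, and its smoothness for $\wt q=0$.

On the domain of $\boldsymbol\lambda$, the two equations above give $\boldsymbol\lambda G-G\boldsymbol\lambda=P\eps U'-P'\eps U$. Hence, with $K_x$ and $K_y$ taken at $(x,x)$,
$$
\Xi\boldsymbol\lambda G=U\boldsymbol\lambda-\kappa\eps U'+K_y\eps U.
$$
Differentiating $U=\Xi G$ twice gives $U''=\Xi''G-(K_x+\kappa')U-\kappa U'$. We substitute this into the equation for $U\boldsymbol\lambda$. The terms with $U'$ cancel, and we find $L\Xi=\Xi\boldsymbol\lambda$ with $q$ as in \eqref{d5}. Therefore
$$
L_xK(x,y)=-K_{yy}(x,y)\eps+K(x,y)\eps\wt\bq(y).
$$
Using this and $K(x,0)=0$, we obtain by differentiation and by integration by parts
\begin{align*}
L(Kf)&=\int_0^x(L_xK)f\,\dd y-\eps(\kappa f)'-\eps K_xf,\\
K\wt Lf&=\int_0^x(L_xK)f\,\dd y-\kappa\eps f'+K_y\eps f-K_y(x,0)\eps f(0).
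\end{align*}
Together with \eqref{d5} this proves \eqref{d6}. In particular, $(I+K)\wt\Phi$ solves $L\Phi=\lambda\Phi$, and it has the Cauchy data of $\Phi$.

\emph{Step 3: Parseval's identity.} We work in $L^2(0,x)$. By \eqref{d4}, the kernel of $(I+K)(I+F)-I$ is upper triangular. Hence so is the kernel of $(I+K)(I+F)(I+K^*)-I$. The latter operator is self-adjoint, so it vanishes. The transform of $f$ for $q$ is the transform of $(I+K^*)f$ for $\wt q$. Thus \eqref{d3} gives \eqref{a3}.
\end{proof}

\section{Surjectivity: proof of Theorem~\ref{thm.GL}(ii)}\label{sec.e}

\subsection{The set-up}
Let $(\nu,\psi)$ satisfy (GL1) and (GL2), and let $\Sigma$ be its matrix. Fix $\ell>2$ and put $a=6\ell$. Let $B$ be given by (GL2) with $b=a$. We shall construct a potential on $[0,\ell)$ following the diagram
$$
(\nu,\psi)\quad\rightarrow\quad A+\ii B\quad\rightarrow\quad\wt q\quad\rightarrow\quad F\quad\rightarrow\quad K\quad\rightarrow\quad q.
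$$

\subsection{Step (i): the auxiliary potential}
Let $q_*$ be the restriction of $A+\ii B$ to $(0,a)$. Consider the potentials $q_*+p$, where $p$ runs over the closed unit ball of $L^2(0,a)$. They are bounded in $L^1$, so one value of $k_0$ serves them all in Lemma~\ref{lma.high} and in \eqref{c4}.

Suppose $p_n\to p$ weakly. For each fixed $k$, solutions with given Cauchy data at $a$ converge in $C^1[0,a]$, by the Gronwall inequality and the Arzel\`a--Ascoli theorem. So $R_1$ and $R_2$ converge pointwise. They are dominated by $C/\abs k$, and hence converge in $L^2(k_0,\infty)$ and $L^2(\ell_0)$ respectively. Thus $p\mapsto\calK(q_*+p)$ is continuous from the weak to the norm topology, and its range is compact.

Let $P_n$ be the orthogonal projection in $L^2(0,a)$ onto the span of $x^{4j+3}$, $0\leq j\leq n$. These monomials form a complete system, so $P_n\to I$ uniformly on compact sets. For large $n$, the map $p\mapsto(P_n-I)\calK(q_*+p)$ therefore sends the unit ball into a compact subset of itself. By Schauder's theorem it has a fixed point $p$. For $\wt q=q_*+p$ we obtain
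$$
A_{\wt q}+\ii B_{\wt q}=A+\ii B+\sum_{j=0}^nc_jx^{4j+3}\quad\text{on }(0,a).
$$
The polynomial causes no harm, because it is odd and
$$
\int_0^\infty x^{4j+3}\ee^{-kx}\sin(kx)\,\dd x=0.
$$
Indeed, let $\wt\nu$, $\wt\Sigma$, $\tau$, $\theta$, $u$ refer to $\wt q$, extended by zero, and let $\mu=\nu-\wt\nu$. By \eqref{c5}, $A_\mu$ is smooth on $(-2a,2a)$, and $\theta=\frac2k\calT B+O(\ee^{-ak})$. With (GL2) this gives
\begin{equation}
\int_{k_0^2}^\infty\abs{\psi(s)-\ee^{\ii\theta(\sqrt s)}}\,\ee^{3\ell\sqrt s}\,\dd\nu(s)<\infty.
\label{e1}
\end{equation}

\subsection{Step (ii): the kernel}
By Lemma~\ref{lma.flat}(iii), $\mu=\mu_1+\mu_2$ with $\mu_2$ being $4\ell$-flat. Take $k_1>k_0$ and $\mu_2^\sharp$ from Lemma~\ref{lma.flat}(i) with $b'=3\ell$. On $(k_1^2,\infty)$ we have
$$
\dd\Sigma_+-\dd\wt\Sigma_+=(\dd\Sigma_+-\Pi_\tau\dd\nu)+\Pi_\tau\dd\mu_1+\Pi_\tau\dd\mu_2.
$$
Denote
$$
N(x,y,k)=\frac{u(x,k)u(y,k)^T}{1+\tau(k)^2};
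$$
for real $k$ this equals $\wt\Phi(x,k^2)\Pi_\tau\wt\Phi(y,k^2)^T$. For $x,y\in[0,\ell]$ define
\begin{align*}
F_+(x,y)={}&\int_{[0,k_1^2]}\wt\Phi(x,s)\,\dd(\Sigma_+-\wt\Sigma_+)\,\wt\Phi(y,s)^T\\
&+\int_{(k_1^2,\infty)}\wt\Phi(x,s)(\dd\Sigma_+-\Pi_\tau\dd\nu)\wt\Phi(y,s)^T\\
&+\int_{(k_1^2,\infty)}N(x,y,\sqrt s)\,\dd\mu_1(s)+\int N(x,y,k)\,\dd\mu_2^\sharp(k).
\end{align*}
Each term has the form \eqref{d1} and satisfies \eqref{d2}. For the second term this follows from \eqref{b4}, \eqref{e1} and the bound $\norm{\wt\Phi}_{C^1[0,\ell]}\leq C\ee^{\ell k}$. For the last two it follows from Lemma~\ref{lma.high}(iii).

Let $f\in C_c^\infty((0,\ell);\bbR^2)$. Since $\int u^Tf=k^{-2}\int u^T\wt Lf$, the function
$g(k)=\iint f(x)^TN(x,y,k)f(y)\dd x\dd y$ is $O(\abs k^{-6}\ee^{2\ell\abs\eta})$. So \eqref{c3} applies to it, and we find
$$
\int\jap{\dd(\Sigma_+-\wt\Sigma_+)\wh f,\wh f}=\jap{F_+f,f},
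$$
with all integrals absolutely convergent. By construction $F_+(x,y)^T=F_+(y,x)$, and the last identity shows that $F_+$ is real. Hence $F=F_++\bJ F_+\bJ^{-1}$ is regular. Using \eqref{a2}, the relation $\wt\Phi(x,-\lambda)=\bJ\wt\Phi(x,\lambda)\bJ^{-1}$ and \eqref{a3} for $\wt\Sigma$, we obtain \eqref{d3} for real test functions. It extends to complex ones because $\Sigma$ and $F$ are real, and to all of $L^2(0,\ell)$ by continuity.

\subsection{Step (iii): the potential}
Proposition~\ref{prp.GL} yields a potential $q^{(\ell)}$ for which $\Sigma$ is a spectral matrix on $[0,\ell-1]$. By Proposition~\ref{prp.uniq}, $q^{(\ell')}=q^{(\ell)}$ on $[0,\ell/2-1]$ whenever $\ell'>\ell$. These potentials therefore define a single $q\in L^1_\loc[0,\infty)$, and $(\nu,\psi)$ is a spectral pair of $q$. This finishes the proof of Theorem~\ref{thm.GL}. \qed

\section{The sum rule: the inequality $\calZ\leq\calE$}\label{sec.f}

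From now on we use, along with $\Psi$, the function $\tau$ related to it by $\Psi=(1-\ii\tau)/(1+\ii\tau)$, as in \eqref{b3}. This M\"obius map is a rotation of the sphere, so $\calA(\Psi)=\calA(\tau)$. The conditions on $\Psi$ in (KS2) mean that $\tau$ is real or infinite on $\bbR_+$ and tends to zero at $+\infty$. We regard $\tau$ as a function of $s$ or of $k=\sqrt s$, as convenient.

\subsection{Functions of finite area}
We use Dufresnoy's theorem \cite{Duf}, \cite[Chapter~6]{Hay}: \emph{if $f$ is meromorphic in a disc with centre $s$ and radius $r$, and the integral of $(f^\#)^2$ over this disc is $\pi t$ with $t<1$, then $r^2f^\#(s)^2\leq t/(1-t)$.}

\begin{lemma}\label{lma.area}
Let $\calA(\tau)\leq C_0$ and $\tau(s)\to0$ as $s\to+\infty$. For each $\delta>0$ there is $C=C(\delta,C_0)$ such that $\abs{\tau(s)}\leq C\abs s^{-1/4}$ whenever $\Re s\geq\delta$ and $\abs s\geq C$.
\end{lemma}
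\begin{proof}
By \eqref{a4}, the integral of $(\tau^\#)^2$ over the disc with centre $s$ and radius $\frac12\Re s$ is at most $C/(\abs s^{1/2}\Re s)$. For large $\abs s$, Dufresnoy's theorem gives $\tau^\#(s)\leq C(\Re s)^{-3/2}\abs s^{-1/4}$. Integrate this bound along the horizontal segment from $s$ to $R+\ii\Im s$, then vertically to $R$, and let $R\to\infty$. The spherical distance from $\tau(s)$ to $0$ is thus at most $C\delta^{-1/2}\abs s^{-1/4}$.
\end{proof}

\subsection{Green's formula}
Put $h(k)=\omega(k^2)=\Re k^3+\abs{\Im k^3}$ for $k\in S$. By a zero of a vector function we mean a common zero of its components.

\begin{lemma}\label{lma.green}
Let a scalar function $D$ and a $\bbC^2$-valued function $y$ be meromorphic near the closed sector $\Omega$. Suppose that $D$ is real on the diagonal and has no non-real zeros or poles in $\Omega$. Suppose that $y$ is real on $\bbR_+$, and extend it to $S$ by reflection. Assume that as $k\to\infty$ in $\Omega$,
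\begin{equation}
\log\abs y=\Re p(k)+O(\abs k^{-4}),\qquad\log\abs D=\Re\bigl(p(k)+p(-\ii k)\bigr)+O(\abs k^{-4}),
\label{f1}
\end{equation}
where $p(k)=p_1/k-p_3/(2k^3)$ with real $p_1,p_3$. Then
\begin{multline}
p_3\leq2\int_0^\infty\log\frac{\abs D}{\abs y}(\sqrt s)\,\dd\nu_0(s)
+\frac{2\sqrt2}\pi\int_0^\infty\log\frac{\abs D}{\abs y^2}(t\ee^{\ii\pi/4})\,t^2\dd t\\
+\frac4{3\pi}\calA(y_1/y_2)+\frac43\sum_{k\in S,\ y(k)=0}h(k),
\label{f2}
\end{multline}
with the zeros counted with multiplicity. Equality holds if $y$ has no poles.
\end{lemma}
\begin{proof}
Put $d=\log\abs D$, $v=\log\abs y$ and $\tau=y_1/y_2$. The functions $d$ and $v$ have finitely many singularities, all logarithmic. Inside $\Omega$ we have $\Delta d=0$. In $S$ the measure $\Delta v$ is $2(\tau^\#)^2\dd^2k$, plus $2\pi$ times the counting measure of the zeros of $y$, minus the same for the poles. By symmetry, the normal derivative of $d$ vanishes on the diagonal, and that of $v$ vanishes on the real axis.

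The functions $\Im k^3$ and $h$ are harmonic in $\Omega$. The first vanishes on the real axis and the second on the diagonal. Apply Green's formula on $\Omega_r=\Omega\cap\{\abs k<r\}$ to the couples $(\Im k^3,d)$ and $(h,v)$, and subtract. The result is
\begin{multline}
-\iint_{\Omega_r}h\,\Delta v=3\int_0^r(d-v)(k)\,k^2\dd k\\
+\frac3{\sqrt2}\int_0^r(d-2v)(t\ee^{\ii\pi/4})\,t^2\dd t+r^7\bigl(r^{-3}I(r)\bigr)',
\label{f3}
\end{multline}
where
$$
I(r)=\int_0^{\pi/4}\bigl(d(r\ee^{\ii\varphi})\sin3\varphi-v(r\ee^{\ii\varphi})(\cos3\varphi+\sin3\varphi)\bigr)\dd\varphi.
$$
Here we have indented the contour at the singularities on the boundary. Those at which the corresponding weight vanishes contribute nothing, and the point masses of $\Delta v$ on $\bbR_+$ enter with half their weight.

Let $r\to\infty$. By \eqref{f1}, the two line integrals converge. The area integral tends to $\frac12\iint_Sh\,\Delta v\in(-\infty,\infty]$. So the last term in \eqref{f3} has a limit, and by l'H\^opital's rule this limit equals $-6\lim r^3I(r)$. Now insert \eqref{f1} into $I(r)$. The term $p_1/k$ contributes $-p_1r^{-1}\int_0^{\pi/4}\cos4\varphi\,\dd\varphi=0$. The term of order $k^{-3}$ contributes the constant $p_3/(2r^3)$ to the integrand. Hence $r^3I(r)\to\pi p_3/8$. Multiplying \eqref{f3} by $4/(3\pi)$ and dropping the contribution of the poles, we obtain \eqref{f2}.
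\end{proof}

\subsection{Normal form and flux}
For a solution $U$ of $LU=k^2U$ put
\begin{equation}
\alpha=\tfrac12(U+\Lambda^{-1}U'),\qquad\beta=\tfrac12(U-\Lambda^{-1}U'),\qquad Z=\begin{pmatrix}\alpha\\\beta\end{pmatrix}.
\label{f4}
\end{equation}
Then $Z'=(k\Gamma+k^{-1}P)Z$, where $\Gamma=\diag(\ii,-1,-\ii,1)$ and
$$
P=\begin{pmatrix}P_0&P_0\\-P_0&-P_0\end{pmatrix},\qquad P_0=\frac12\begin{pmatrix}-\ii V&\ii W\\-W&-V\end{pmatrix}.
$$

\begin{lemma}\label{lma.nf}
Let $q\in C^\infty[0,a]$. There is a smooth matrix function $T=I+k^{-2}T_2+k^{-3}T_3+k^{-4}T_4$, where the $T_j(x)$ have zero diagonal and vanish on every interval where $q=0$, such that $\wt Z=T^{-1}Z$ satisfies
$$
\wt Z'=\bigl(k\Gamma-\calD+O(\abs k^{-4})\bigr)\wt Z
$$
for large $\abs k$. Here $\calD=O(1/\abs k)$ is diagonal, and its first two entries are $\varpi(x,-\ii k)$ and $\varpi(x,k)$, where
$$
\varpi(x,k)=\frac V{2k}-\frac{V^2+2W^2}{8k^3}.
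$$
\end{lemma}
\begin{proof}
Write $-\calD=k^{-1}\Gamma_1+k^{-3}\Gamma_3$ and compare the powers $k^{-1}$, $k^{-2}$, $k^{-3}$ in $T'+T(k\Gamma-\calD)=(k\Gamma+k^{-1}P)T$. We get
$$
[T_2,\Gamma]=P-\Gamma_1,\qquad[T_3,\Gamma]=-T_2',\qquad[T_4,\Gamma]=PT_2-T_2\Gamma_1-T_3'-\Gamma_3.
$$
The entries of $\Gamma$ are distinct, so these equations are solvable if $\Gamma_1$ and $\Gamma_3$ are the diagonal parts of $P$ and $PT_2$. From the first equation,
$$
(T_2)_{31}=\tfrac V4,\quad(T_2)_{42}=-\tfrac V4,\quad(T_2)_{21}+(T_2)_{41}=(T_2)_{12}+(T_2)_{32}=-\tfrac W2.
$$
Hence $(\Gamma_3)_{11}=(V^2+2W^2)/(8\ii)$ and $(\Gamma_3)_{22}=(V^2+2W^2)/8$, as required.
\end{proof}

The \emph{flux} $[U]=\Im\jap{\eps U',U}$ of a vector solution satisfies
\begin{equation}
[U]'=-(\Im k^2)\abs U^2.
\label{f5}
\end{equation}
Let $k>0$, so that the flux is constant. From \eqref{f4},
\begin{equation}
[U]=k(\abs{\alpha_1}^2-\abs{\beta_1}^2)\quad\text{at any point where }\alpha_2=0.
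\label{f6}
\end{equation}
Suppose that $U'(0)=M\eps U(0)$ with $\Im M=kw\Pi_\tau$, and let $n=(\tau,1)^T$. Then evaluation at $x=0$ gives
\begin{equation}
[U]=kw\,\abs{\det(U(0),n)}^2/\abs n^2.
\label{f7}
\end{equation}

\subsection{Smooth potentials}

\begin{lemma}\label{lma.smooth}
If $q\in C_c^\infty(0,a)$, then its pair is admissible and $\calZ(\nu,\psi)\leq\calE(q)$.
\end{lemma}
\begin{proof}
The matrix solution $\mathbf E$ that equals $\ee^{\Lambda x}$ for $x\geq a$ has the columns $-\bJ E(x,-\ii k)$ and $E(x,k)$. Put
$$
y(k)=E(0,k),\qquad D(k)=\det\mathbf E(0,k)=y(-\ii k)^Ty(k).
$$
These functions are entire. Since $L$ has no non-real eigenvalues, $D\neq0$ inside $\calQ$, so all zeros of $y$ in $S$ are real. The function $M=\mathbf E'(0)\mathbf E(0)^{-1}\eps$ is meromorphic in $k$, so $\nu_{\rm s}$ is discrete. By \eqref{b7}, both the density and the atoms of $\Sigma$ on $\bbR_+$ annihilate $\eps y$. Hence $\psi=\Psi$ away from the zeros of $y$, where $\Psi$ corresponds to $\tau=y_1/y_2$.

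Next we find the asymptotics. Put $p(k)=\int_0^a\varpi\,\dd x$, so that $p_3=\calE(q)$. In Lemma~\ref{lma.nf} we have $T=I$ at $x=0$ and $x=a$. Let $\delta_j$ be the standard basis of $\bbC^4$, and let $Z_1$, $Z_2$ correspond to the columns of $\mathbf E$. For $k\in S$, the entry $-k$ of $k\Gamma$ has the least real part. Integrating from $a$ to $0$ and using the Gronwall inequality, we find
$$
Z_2(0)=\ee^{p(k)}\bigl(\delta_2+O(\abs k^{-4})\bigr),\qquad k\in S.
$$
For $k\in\calQ$, the sum $\ii k-k$ has the least real part among the sums of two entries of $k\Gamma$. The same argument in the exterior square gives
$$
(Z_1\wedge Z_2)(0)=\ee^{p(k)+p(-\ii k)}\bigl(\delta_1\wedge\delta_2+O(\abs k^{-4})\bigr),\qquad k\in\calQ.
$$
For the matrices $\alpha$, $\beta$ built from $\mathbf E$ at $x=0$, this gives the asymptotics of $\det\alpha$ and the bound $\beta\alpha^{-1}=O(\abs k^{-4})$. Since $\mathbf E(0)=\alpha+\beta$ and $\mathbf E'(0)=\Lambda(\alpha-\beta)$, we obtain \eqref{f1} and
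\begin{equation}
M-\Lambda\eps=O(\abs k^{-3}),\qquad k\in\calQ.
\label{f8}
\end{equation}

By \eqref{f8}, the measure $\Sigma-\Sigma_0$ is finite, $M-\Lambda\eps$ is its Cauchy transform, and its total mass is zero. Therefore $\nu-\nu_0$ has zero mass, and $\calS(\nu)=-\int\log w\,\dd\nu_0$. Finally,
\begin{equation}
w\abs D^2=\abs y^2\quad\text{on }\bbR_+,\qquad D=\abs y^2\quad\text{on the diagonal}.
\label{f9}
\end{equation}
The first identity is \eqref{f6}, \eqref{f7} for the first column of $\mathbf E$. The second holds because $-\ii k=\bar k$ on the diagonal. Lemma~\ref{lma.green} now gives
$$
\calE(q)=\calS(\nu)+\frac4{3\pi}\calA(\Psi)+\frac43\sum_{k>0,\ y(k)=0}k^3.
$$
Every exceptional point is the square of a zero of $y$, and the lemma follows.
\end{proof}

\subsection{Semicontinuity}

\begin{proposition}\label{prp.upper}
If $q\in L^2(\bbR_+)$, then its pair is admissible and $\calZ(\nu,\psi)\leq\calE(q)$.
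\end{proposition}
\begin{proof}
Take $q_n\in C_c^\infty(\bbR_+)$ with $q_n\to q$ in $L^2$. By Lemma~\ref{lma.cont}, $\Sigma_n\to\Sigma$ and $\nu_n\to\nu$ vaguely. The entropy is vaguely lower semicontinuous, because of the standard variational formula (cf. \cite[Section~5]{KS1})
$$
\calS(\nu)=\sup\Bigl\{\int\log(1+\varphi)\,\dd\nu_0-\int\varphi\,\dd\nu:\ \varphi\in C_c[0,\infty),\ \varphi>-1\Bigr\}.
$$

On the half-plane $\Re s>0$ consider the measures
$$
\mu_n=(\tau_n^\#)^2\dd^2s+\pi\sum_j\delta_{s_{n,j}},
$$
where $s_{n,j}$ are the exceptional points for $q_n$. By Lemma~\ref{lma.smooth},
$\calS(\nu_n)+\frac4{3\pi}\int\omega\,\dd\mu_n\leq\calE(q_n)$. Along a subsequence, $\mu_n\to\mu$ vaguely in the open half-plane, and
\begin{equation}
\calS(\nu)+\frac4{3\pi}\int\omega\,\dd\mu\leq\calE(q).
\label{f10}
\end{equation}
The set $\Delta=\{s:\mu(\{s\})\geq\pi\}$ is discrete, and $\Delta\cap\bbR_+$ is bounded. Any point outside $\Delta$ is the centre of a closed disc of $\mu$-measure less than $\pi$. For large $n$ the $\mu_n$-measure of this disc stays below a constant less than $\pi$. Hence the disc contains no $s_{n,j}$, and $\tau_n^\#$ is uniformly bounded near its centre by Dufresnoy's theorem.

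By Marty's normality criterion, a subsequence of $\tau_n$ converges in the spherical metric, locally uniformly off $\Delta$, to a function $\tau$. Lemma~\ref{lma.area} applies to $\tau_n$ uniformly in $n$. So $\tau$ is meromorphic off $\Delta$ and $\tau(s)\to0$ as $s\to+\infty$. Off $\Delta$ we have $(\tau^\#)^2\dd^2s\leq\mu$. Thus $\tau$ has finite spherical area near each point of $\Delta$, and by Picard's theorem it extends meromorphically to these points. It is real or infinite on $\bbR_+$, and
\begin{equation}
\mu\geq(\tau^\#)^2\dd^2s+\pi\sum_{s\in\Delta}\delta_s.
\label{f11}
\end{equation}
On a compact subset of $\bbR_+\setminus\Delta$ we have $\Tr((I-\Pi_{\tau_n})\dd\Sigma_n)=0$ for large $n$, and this passes to the limit. By \eqref{b4}, $\psi=\Psi$ holds $\nu$-a.e. on $\bbR_+\setminus\Delta$. All exceptional points therefore lie in $\Delta$, and the claim follows from \eqref{f10} and \eqref{f11}.
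\end{proof}

\section{The sum rule: surjectivity and the inequality $\calE\leq\calZ$}\label{sec.g}

\subsection{The set-up}
Consider matrices of pairs written in the form
\begin{equation}
\dd\Sigma_+=\Pi_\tau\,\dd\nu_*+\sum_j\Sigma_j\delta_{s_j},
\label{g1}
\end{equation}
with $s_j>0$ and real matrices $\Sigma_j\geq0$. The direction of the projection at $s=0$ does not affect $\Sigma$. To such a representation we assign the number
$$
\calZ^*=\calS(\nu_*)+\frac4{3\pi}\calA(\tau)+\sum_j\Bigl(\Tr\Sigma_j+\frac43s_j^{3/2}\Bigr).
$$
An admissible pair has a representation with $\calZ^*=\calZ(\nu,\psi)$, in which the $s_j$ are its exceptional points. We call \eqref{g1} \emph{tame} if
\begin{itemize}
\item the sum over $j$ is finite;
\item $\tau$ is meromorphic near the closed half-plane $\Re s\geq0$, real or infinite on $[0,\infty)$, and $O(\exp(-c\abs s^{3/4}))$ at infinity in this half-plane, for some $c>0$;
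\item $\dd\nu_*=w\,\dd\nu_0$, where $w$ is positive and real-analytic on $[0,\infty)$, and $w-1$ and $w'$ are $O(\ee^{-s})$.
\end{itemize}
We solve the inverse problem for tame data and then approximate.

\subsection{Tame data}

\begin{proposition}\label{prp.tame}
A tame $\Sigma$ is the spectral matrix of a potential $q\in L^2(\bbR_+)$ with $\calE(q)\leq\calZ^*$.
\end{proposition}
\begin{proof}
\emph{Step 1: the potential and its Weyl solution.} Put $\sigma=\Sigma-\Sigma_0$. Then $\sigma(\bbR)=mI$, where $m$ is the total mass of $\nu-\nu_0$. Since $\int\ee^{b\sqrt{\abs t}}\dd\abs\sigma<\infty$ for all $b$, the kernel
$F(x,y)=\int\Phi_0(x,t)\dd\sigma(t)\Phi_0(y,t)^T$
is regular for $\wt q=0$ on every interval, and \eqref{d3} holds. Proposition~\ref{prp.GL} gives a smooth $q$ on $[0,\infty)$ for which $\Sigma$ is a spectral matrix. Equation \eqref{d4} reads
\begin{equation}
K(x,y)=-\int\Phi(x,t)\,\dd\sigma(t)\,\Phi_0(y,t)^T.
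\label{g2}
\end{equation}
We do not yet know that $q\in L^2$, so we define $X$ and $M$ directly. For $z=k^2$ with $k$ inside $\calQ$, let
$$
X=(I+K)\Bigl(X_0+\int\frac{\Phi_0(\cdot,t)\dd\sigma(t)}{t-z}\Bigr),\qquad M=\Lambda\eps+\int\frac{\dd\sigma(t)}{t-z}.
$$
By \eqref{d6} and \eqref{g2}, $(L-z)X=K_y(x,0)+\int\Phi\,\dd\sigma=0$. Also $X(0)=\eps$ and $X'(0)=M$. The symmetries \eqref{b5} are inherited from $X_0$, $K$ and $\sigma$.

Let $f$ have compact support. The free transform of $X_0$ is $(t-z)^{-1}I$, and that of $(I+K^*)f$ is $\wh f$. Hence $\int X^Tf\,\dd x=\int(t-z)^{-1}\dd\Sigma\,\wh f$. By \eqref{a3} and the Cauchy--Schwarz inequality,
\begin{equation}
(\Im z)\norm{Xc}^2\leq\jap{(\Im M)c,c},\qquad c\in\bbC^2.
\label{g3}
\end{equation}

The function $M$ continues meromorphically in $k$ to a neighbourhood of $\Omega$. Indeed, let $R(s)=w(s)\Pi_{\tau(s)}$; this matrix is real-analytic on $[0,\infty)$. Near a point $k>0$, the difference $M-\ii kR(k^2)$ has real boundary values and continues by reflection. Near $z=0$ the same applies to the bounded function $M-\ii kR(z)-k\bJ R(-z)\bJ^{-1}$. The only poles of $M$ in $\Omega$ are the points $\sqrt{s_j}$, and they are simple. The same is true of $X$.

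\emph{Step 2: the functions $D$ and $y$.} Fix $a>0$. Let $\alpha$, $\beta$, $Z$ be built by \eqref{f4} from the matrix solution $X\eps$. With $n=(\tau,1)^T$ put
$$
D=\frac{\ee^{(\ii-1)ka}}{\det\alpha(a)},\qquad y=\frac{\ee^{-ka}}{(\alpha(a)n)_2}\,n.
$$
Step~3 will show that the denominators do not vanish identically. For real $k$ we have $(\Im M)\eps n=0$, so the solution $X\eps n$ is real, and therefore $y$ is real. The vector $y$ is unchanged when $n$ is multiplied by a scalar function, so locally we may take $n$ analytic and non-vanishing. It follows that the zeros of $y$ in $\Omega\setminus\{0\}$ are simple and lie among the points $\sqrt{s_j}$.

Let $\Im z>0$ and $U=Xc\neq0$. By \eqref{f5} and \eqref{g3}, $[U](a)\geq(\Im z)\int_a^\infty\abs U^2>0$. On the other hand, $U'(a)=-\Lambda U(a)$ would give $[U](a)=-\xi\abs{U_1}^2-\eta\abs{U_2}^2\leq0$. So $\alpha(a)$ is invertible, and $D$ has no non-real zeros or poles in $\Omega$.

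On the diagonal, $\bJ\overline\Lambda\bJ^{-1}=\Lambda$, and \eqref{b5} gives $\bJ\overline\alpha\bJ^{-1}=\alpha$. This means that $\alpha^*\alpha=(\det\alpha)I$. Hence $D>0$ there, and
\begin{equation}
\frac D{\abs y^2}=\frac{\abs{(\alpha(a)n)_2}^2}{\abs{\alpha(a)n}^2}\leq1\quad\text{on the diagonal}.
\label{g4}
\end{equation}
For real $k$ take $U=X\eps b$ with $b=(\alpha_{22}(a),-\alpha_{21}(a))^T$. Then $\alpha(a)b=(\det\alpha(a),0)^T$ and $\det(b,n)=(\alpha(a)n)_2$. By \eqref{f6} and \eqref{f7}, $w\abs{(\alpha(a)n)_2}^2\leq\abs n^2\abs{\det\alpha(a)}^2$, that is,
\begin{equation}
w\abs D^2\leq\abs y^2\quad\text{on }\bbR_+.
\label{g5}
\end{equation}

\emph{Step 3: asymptotics.} We insert \eqref{g2} into the definition of $X$ and use the identity
$$
(t-z)\int_0^x\Phi_0(y,t)^TX_0(y,z)\,\dd y=I+(\Phi_0^T\eps X_0'-\Phi_0'^T\eps X_0)(x).
$$
This gives $X\eps=Y\ee^{\Lambda x}$, where
$$
Y(x,k)=I+\int\frac{\Phi(x,t)\,\dd\sigma(t)\,(\Phi_0'(x,t)-\Phi_0(x,t)\Lambda)\eps}{t-z}.
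$$
Outside a compact set, $\sigma$ has a $C^1$ density which, together with its derivative, is $O(\exp(-c\abs t^{3/4}))$. The Cauchy transforms here, and their $x$-derivatives, are therefore $O(1/\abs z)$ uniformly up to the real axis. Thus $Y-I$, $Y'$ and $Y''$ are $O(1/\abs k)$ uniformly for $x\in[0,a]$ and large $k\in\Omega$. For the same reason, $M=\Lambda\eps-mk^{-2}I+O(\abs k^{-4})$.

Consider the $4\times2$ matrix $N=Z\ee^{-\Lambda x}$. By the above, $N=\left(\begin{smallmatrix}I\\0\end{smallmatrix}\right)+O(1/\abs k)$ and $N'=O(1/\abs k)$. The equation for $Z$ gives $N_{lj}'=k(\Gamma_{ll}-\Gamma_{jj})N_{lj}+O(1/\abs k)$, so $N_{lj}=O(\abs k^{-2})$ for $l\neq j$. Since $T_2$ and $T_3$ have zero diagonal, $(T^{-1}N)_{jj}=N_{jj}+O(\abs k^{-4})$. Now Lemma~\ref{lma.nf} yields
$$
N_{jj}(a)=N_{jj}(0)\exp\Bigl(-\int_0^a\calD_{jj}\,\dd x\Bigr)+O(\abs k^{-4}),\qquad j=1,2.
$$
The values at zero are found from
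$$
\alpha(0)=\tfrac12(I+\Lambda^{-1}M\eps)=I-\frac m2\diag\bigl((-\ii k)^{-3},k^{-3}\bigr)+O(\abs k^{-5}).
$$
Hence, up to $O(\abs k^{-4})$, we have $N_{11}(a)=\ee^{-p(-\ii k)}$ and $N_{22}(a)=\ee^{-p(k)}$, where
$$
p(k)=\int_0^a\varpi\,\dd x+\frac m{2k^3},\qquad p_3=\calE(q1_{[0,a]})-m.
$$
At $x=a$ we have $D^{-1}=N_{11}N_{22}-N_{12}N_{21}$ and $y=n/(N_{22}+N_{21}\ee^{(1+\ii)ka}\tau)$. Since $\tau=O(\exp(-c\abs k^{3/2}))$, the asymptotics \eqref{f1} follow.

\emph{Step 4: conclusion.} Lemma~\ref{lma.green}, together with \eqref{g4} and \eqref{g5}, gives
$$
\calE(q1_{[0,a]})\leq m-\int\log w\,\dd\nu_0+\frac4{3\pi}\calA(\tau)+\frac43\sum_js_j^{3/2}=\calZ^*.
$$
It remains to let $a\to\infty$.
\end{proof}

\subsection{Approximation by tame data}

\begin{lemma}\label{lma.approx}
The matrix of an admissible pair $(\nu,\psi)$ is a vague limit of tame matrices with $\limsup\calZ^*\leq\calZ(\nu,\psi)$.
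\end{lemma}
\begin{proof}
We modify \eqref{g1} in four steps. At each step the new matrices converge vaguely to the previous one, and the upper limit of $\calZ^*$ does not exceed its previous value. A diagonal argument then proves the lemma. In Steps~1--3, vague convergence follows by dominated convergence.

\emph{Step 1.} Keep only finitely many terms of the sum over $j$.

\emph{Step 2.} Replace $\tau(s)$ by $\tau(s+\delta)$, where $\delta\to0$. By \eqref{a4}, $\omega(s-\delta)\leq3\omega(s)$ for $\Re s>\delta$, so $\calA$ converges. The new $\tau$ is meromorphic near $\Re s\geq0$, and by Lemma~\ref{lma.area} it tends to zero at infinity in this half-plane.

\emph{Step 3.} Replace $\tau$ by $g_\delta\tau$, where $g_\delta(s)=\exp(-\delta(s+1)^{3/4})$ and $\delta\to0$. Then $(g_\delta\tau)^\#\to\tau^\#$ uniformly on compact subsets of the closed half-plane. Take $R$ such that $\abs\tau\leq1$ for $\abs s\geq R$. There $(g_\delta\tau)^\#\leq\abs{\tau'}+C\abs{\tau/s}$ with $C$ independent of $\delta$, and $\abs{\tau'}\leq2\tau^\#$. On each ray, Hardy's inequality gives
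$$
\int_R^\infty r^{1/2}\abs\tau^2\dd r\leq\frac{16}9\int_R^\infty r^{5/2}\abs{\tau'}^2\dd r.
$$
Since $\omega$ is homogeneous of degree $3/2$, the function $\omega\abs{\tau/s}^2$ is integrable over $\abs s\geq R$. So $\calA$ converges by dominated convergence. Now $\tau$ has all the required properties.

\emph{Step 4.} The projection $\Pi_\tau$ is now continuous on $[0,\infty)$, so it suffices to approximate $\nu_*$ vaguely. Replace $\nu_*$ by $\nu_0$ on $(R,\infty)$, with $R$ large. On each interval of a fine partition of $[0,R]$, replace it by the multiple of $\nu_0$ with the same mass. By Jensen's inequality this does not increase $\calS$. The resulting density is a positive step function equal to $1$ near infinity. Extend it by $1$ to the negative axis and convolve it with a narrow Gaussian. This gives densities $w$ of the required kind, and $\calS$ converges by dominated convergence.
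\end{proof}

\section{Proofs of Theorems~\ref{thm.KS}, \ref{thm.homeo} and \ref{thm.cons}}\label{sec.h}

\subsection{Proof of Theorem~\ref{thm.KS}}
By Proposition~\ref{prp.upper}, the spectral map sends $L^2$ into the admissible pairs, with $\calZ\leq\calE$. It is injective by Theorem~\ref{thm.GL}(i).

Let $(\nu,\psi)$ be admissible, with the matrix $\Sigma$. By Lemma~\ref{lma.approx} and Proposition~\ref{prp.tame}, there are $q_n\in L^2$ with $\Sigma_{q_n}\to\Sigma$ vaguely and $\limsup\calE(q_n)\leq\calZ(\nu,\psi)$. A subsequence converges weakly to some $q$, and $\calE(q)\leq\calZ(\nu,\psi)$. By Lemma~\ref{lma.cont}, $\Sigma_q=\Sigma$. This proves both the surjectivity and \eqref{a5}. \qed

\subsection{Proof of Theorem~\ref{thm.homeo}}
If $q_n\to q$, apply Lemma~\ref{lma.cont} and \eqref{a5}. Conversely, the convergence of $\calZ$ means that $\calE(q_n)\to\calE(q)$, so the sequence $q_n$ is bounded. By Lemma~\ref{lma.cont} and injectivity, its only weak limit point is $q$. Since $\calE^{1/2}$ is an equivalent real Hilbert norm on $L^2$, the convergence is in norm. \qed

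\subsection{Proof of Theorem~\ref{thm.cons}}
(i) The part of $\abs H$ on $(0,\infty)$ is unitarily equivalent to the part of the hermitisation on $(0,\infty)$, and hence to multiplication by $s$ in $L^2((0,\infty),\Sigma)$. The kernel of $H$ is at most one-dimensional. We have $w>0$ a.e. by (KS1), and $\dd\Sigma/\dd\nu$ has rank one off the exceptional points by (KS2). The inequality follows from \eqref{a5}.

(ii) Conjugation by $\eps$ turns $L$ into the expression for $\bar q$, and it turns the matrix of $(\nu,\psi)$ into that of $(\nu,\bar\psi)$. By uniqueness, $q$ is real if and only if $\psi$ is real, and this forces $\Psi=1$. For real $q$ we have $L=H\oplus(-H)$, so the spectral measure of $H$ is $\Sigma_{11}$. On the negative axis this is the reflection of $\frac12(1-\psi)\dd\nu$.

(iii) The pair $(\nu,1)$ satisfies (GL1) and (GL2) with $B=0$, and in the $L^2$ case it is admissible. Its potential is real by the argument in (ii), and $\Sigma_{11}=\nu$. \qed

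\section{Example: one point mass}\label{sec.ex}

Let $r>0$ and $c=c_1+\ii c_2\neq0$. Take $\nu=\nu_0+\abs c^2\delta_{r^2}$, with $\psi(r^2)=\bar c/c$ and $\psi=1$ elsewhere. Then $\calS(\nu)=\abs c^2$ and $\Psi=1$, and the point $r^2$ is exceptional exactly when $c_2\neq0$. Put
$$
u(x)=\frac{c_1\sin rx+\ii c_2\sinh rx}r,\qquad G(x)=1+\int_0^x\abs u^2\dd y.
$$
We identify real matrices commuting with $\bJ$ with complex numbers. Then $F(x,y)=u(x)\overline{u(y)}$ and $K(x,y)=-F(x,y)/G(x)$, and \eqref{d5} gives
$$
q=-2(\log G)''-2\ii\,\frac{\Im(\bar uu')}G.
$$
The equation $-u''=r^2\bar u$ implies that $\abs{u'}^2+r^2\Re u^2=\abs c^2$, and hence $G'''=4\abs{u'}^2-2\abs c^2$. Using this, one checks that
$$
\frac{V^2+2W^2}4=\frac{\dd}{\dd x}\Bigl(-\frac{\abs c^2}G+\frac{G'G''}{2G^2}-\frac{G'^3}{3G^3}\Bigr).
$$
If $c_2=0$, then $G$ grows linearly and $\calE(q)=\abs c^2$. If $c_2\neq0$, then $G'/G\to2r$ and $G''/G\to4r^2$, so
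$$
\calE(q)=\abs c^2+\tfrac43r^3.
$$
Both values agree with \eqref{a5}. Letting $c\to0$ with $c_2\neq0$ shows that the constant $3/16$ in Theorem~\ref{thm.cons}(i) is sharp.

\end{document}
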